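\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\SDP}{\operatorname{SDP}}
\newcommand{\tr}{\operatorname{tr}}

\title{No Small Semidefinite Program Beats $n^{1/4}$\\ for Densest-$k$-Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, unconditionally, that every polynomial-size semidefinite relaxation of Densest $k$-Subgraph has integrality gap $\tilde\Omega(n^{1/4})$ for $k=\lfloor\sqrt n\rfloor$. This matches the exponent of the best known approximation algorithm. The bound degrades smoothly with the size of the relaxation: for suitable $k$, relaxations of size $\exp(n^{4\eps})$ have gap $\tilde\Omega(n^{1/4-\eps})$, and any constant gap requires size $2^{\Omega(n)}$. A gap near $n^{1/4}$ was previously known for the Sherali--Adams and sum-of-squares hierarchies. Our result covers all semidefinite extended formulations, and for $k=\lfloor\sqrt n\rfloor$ it holds on almost every sparse random graph.

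We use the pseudo-calibration construction of Barak et al. Our analysis exposes the graph one pair at a time and follows the distance from a moment matrix to the positive semidefinite cone.
\end{abstract}

\section{Introduction}

For a graph $G$ and a set $S$ of vertices, let $e_G(S)$ be the number of edges inside $S$.

\begin{problem}[Densest $k$-Subgraph]
Given a graph $G$ on $[n]$ and an integer $k$, find the maximum $\OPT(G)$ of $e_G(S)$ over all sets $S$ of size $k$.
\end{problem}

The best known polynomial-time algorithm, due to Bhaskara, Charikar, Chlamt\'a\v{c}, Feige and Vijayaraghavan \cite{BCCFV10}, has ratio $O(n^{1/4+\eps})$. The central question about the problem is whether the exponent $1/4$ can be improved.

Braverman, Ko, Rubinstein and Weinstein \cite{BKRW17} showed that the Exponential Time Hypothesis (ETH) makes it quasi-polynomially hard to tell a graph with a $k$-clique from one whose $k$-subgraphs have density at most $1-\eps$. Manurangsi \cite{Man17} raised the gap to $n^{1/(\log\log n)^{c}}$. Refutations of ETH have since been announced; see \cite{MIT26} for an account, including the hardness that survives under a weaker hypothesis. Whatever the hypothesis, instances that contain a $k$-clique cannot give a polynomial gap, or a lower bound beyond quasi-polynomial time for a constant gap \cite{FS97}. For this reason \cite[Section 1.1]{BKRW17} asks for stronger lower bounds on sparse instances, pointing to the failure there of the known linear and semidefinite programs.

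We prove such lower bounds for \emph{all} linear and semidefinite relaxations, with no complexity assumption. The model is the standard one of extended formulations \cite{Yan91,BFPS12,LRS15}. The feasible region is an affine slice of the cone of $r\times r$ positive semidefinite matrices, chosen arbitrarily for the given $n$ and $k$. The input graph determines the objective function, and $r$ is the \emph{size} (Definition~\ref{def:sdp}).

\begin{theorem}[Main Result]\label{thm:main}
There is a universal constant $c>0$ such that, for all $2\le k\le n$ and $r\ge2$, every semidefinite relaxation of {\sc Densest $k$-Subgraph} of size $r$ has integrality gap at least
\[
\frac{c}{\ln(\e n/k)}\cdot\sqrt{\frac{k}{k^2/n+\ln r}}\,.
\]
\end{theorem}

Three choices of $k$ illustrate the range of the theorem.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item For $k=\lfloor\sqrt n\rfloor$, relaxations of polynomial size have gap $\Omega(n^{1/4}/\log^{3/2}n)$.
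\item For $0<\eps<1/4$ and $k=\lceil n^{1/2+2\eps}\rceil$, relaxations of size $\exp(n^{4\eps})$ have gap $\Omega(n^{1/4-\eps}/\log n)$.
\item For every constant $g$ there is an $\alpha>0$ such that, for $k=\lfloor\alpha n\rfloor$, relaxations with gap at most $g$ have size $2^{\Omega(n)}$.
\end{enumerate}
\end{corollary}

Our method also bears on two neighbouring problems, {\sc Dense versus Random} and {\sc Max 2CSP}.

The {\sc Dense versus Random} conjecture \cite{BCCFV10,CDK12} is the main reason to believe that $1/4$ is the right exponent. In its extremal case $k=\sqrt n$ and the input is $G(n,1/k)$, whose $k$-subgraphs have average degree $O(\log n)$. The conjecture predicts that no efficient algorithm can rule out a $k$-subgraph of average degree $n^{1/4-\eps}$. We confirm this prediction for semidefinite relaxations.

\begin{theorem}[Random graphs]\label{thm:random}
Let $k=\lfloor\sqrt n\rfloor$ and $n\le r\le\exp(n^{0.49})$. For every semidefinite relaxation of size $r$, with probability $1-o(1)$ over $G\sim G(n,1/k)$,
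\[
\OPT(G)=O(k\log n)\qquad\text{and}\qquad \SDP(G)=\Omega\big(k\,n^{1/4}/\sqrt{\log r}\big).
\]
\end{theorem}

The usual eigenvalue bound is a relaxation of size $n$, and it has value $O(kn^{1/4})$ on these graphs. So on this distribution, no relaxation of size $r$ improves on the eigenvalue bound by more than a factor $O(\sqrt{\log r})$.

{\sc Max 2CSP} with $k$ variables and alphabet size $q$ is the variant of {\sc Densest $k$-Subgraph} in which $n=kq$ and $S$ must take one vertex from each of $k$ groups of size $q$. Our proof of Theorem~\ref{thm:main} covers this variant too. Thus relaxations of {\sc Max 2CSP} of size at most $\e^{k/q}$ have gap $\Omega(\sqrt q/\log q)$.

Earlier integrality gaps for {\sc Densest $k$-Subgraph} concern particular hierarchies. Bhaskara et al.\ \cite{BCVGZ12} proved a gap of $\tilde\Omega(n^{1/4})$ for $\Omega(\log n/\log\log n)$ rounds of Sherali--Adams (see also \cite{CM18}), and a gap of $n^{2/53-\eps}$ for $n^{\Omega(\eps)}$ rounds of sum-of-squares. The work closest to ours is that of Jones, Potechin, Rajendran and Xu \cite{JPRX23}. They prove that sum-of-squares of a small polynomial degree fails below the log-density threshold for $k\le\sqrt n$, which gives a gap of $n^{1/4-\eps}$ for that hierarchy. Their bounds are stronger than ours when $k$ is polynomially smaller than $\sqrt n$.

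For general semidefinite relaxations, Lee, Raghavendra and Steurer \cite{LRS15} showed how to transfer sum-of-squares lower bounds. Their transfer hides a small hard instance inside a much larger one, and for constant-factor approximation it gives quasi-polynomial size bounds. Kothari, Meka and Raghavendra \cite{KMR17} obtained weakly exponential bounds for linear programs, with a polynomial increase in the instance size. An increase of this kind loses the exponent $1/4$. We work directly with the hard instance and use no earlier lower bound.

\subsubsection*{Techniques}

A relaxation assigns a positive semidefinite matrix $Y_S$ to each $k$-set $S$. Given a random graph $G$, we form a signed average of these matrices. The weight of $S$ is the low-degree part of the likelihood ratio for the hypothesis that a dense subgraph was planted on $S$. This is \emph{pseudo-calibration}, introduced by Barak et al.\ \cite{BHKKMP16} for the sum-of-squares relaxation of planted clique. After normalization the signed average satisfies all linear constraints, and its objective value is large in expectation. The difficulty is to show that it is positive semidefinite. The proofs in \cite{BHKKMP16,JPRX23} expand the matrix in graph matrices and factor it approximately. That is not available here, because we know nothing about the matrices $Y_S$.

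We embed the signed average in a larger moment matrix $M$ and expose the randomness one sample at a time. This turns $M$ into a martingale that starts inside the positive semidefinite cone. Up to a very small truncation error, the increment caused by a pair $e$ is a multiple of a matrix that has two descriptions:
\[
V_eM\qquad\text{and}\qquad V_eMV_e^{\top}.
\]
Here $V_e$ is the operator of multiplication by the indicator of $e\subseteq S$. The first description shows that the increment is small on the negative eigenspace of $M$ whenever the negative eigenvalues are small. Together, the two descriptions show that each step is close to a congruence, so it hardly creates new negative directions. The expected squared distance to the cone therefore satisfies a linear recurrence, and it stays exponentially small. It is so small that a factor polynomial in $r$ does no harm, which is why the argument applies to every relaxation.

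\subsection{Open problems}

\paragraph{Beyond convex relaxations}
Our theorems do not apply to arbitrary algorithms, or to programs whose constraints depend on the input graph. In particular they do not give {\bf NP}-hardness.

\begin{problem}[Polynomial hardness]
Show, under a standard worst-case assumption, that {\sc Densest $k$-Subgraph} is hard to approximate within $n^{\eps}$ for some constant $\eps>0$.
\end{problem}

\paragraph{Smaller subgraphs}
For $k=n^\alpha$ with $\alpha<1/2$, Theorem~\ref{thm:main} gives a gap of about $n^{\alpha/2}$. The log-density prediction is $n^{\alpha(1-\alpha)}$.

\begin{problem}[The full log-density curve]
Prove a gap of $n^{\alpha(1-\alpha)-o(1)}$ for all polynomial-size semidefinite relaxations and every $\alpha<1/2$.
\end{problem}

\section{Preliminaries}

We write $N=\binom n2$. For $A,S\subseteq[n]$, let $x_A(S)$ be $1$ if $A\subseteq S$ and $0$ otherwise. The letter $e$ denotes a pair of vertices, and $\e$ is the base of the natural logarithm.

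\subsection{Matrices}

All matrices are real. We write $\langle X,Y\rangle=\tr(X^\top Y)$, $\|X\|$ for the Frobenius norm, and $\|X\|_{\rm op}$ for the operator norm. Recall that $\|XY\|\le\|X\|\,\|Y\|_{\rm op}$.

A symmetric matrix has a unique decomposition $M=M_+-M_-$ with $M_+,M_-\succeq0$ and $M_+M_-=0$. Our potential function is the squared distance to the positive semidefinite cone:
\[
\Phi(M):=\|M_-\|^2=\min_{Y\succeq0}\|M-Y\|^2 .
\]
The second expression shows that passing to a principal submatrix cannot increase $\Phi$.

\subsection{Semidefinite relaxations}

Let $\cS$ be a family of $k$-subsets of $[n]$, and put $\OPT(G)=\max_{S\in\cS}e_G(S)$.

\begin{definition}[Semidefinite relaxation]\label{def:sdp}
A \emph{semidefinite relaxation of size $r$} for $\cS$ consists of
\begin{itemize}
\item a set $\cK$, the intersection of the cone of $r\times r$ positive semidefinite matrices with an affine subspace;
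\item a point $Y_S\in\cK$ for each $S\in\cS$;
\item for each graph $G$ on $[n]$, an affine function $\ell_G$ with $\ell_G(Y_S)=e_G(S)$ for all $S\in\cS$.
\end{itemize}
Its value is $\SDP(G)=\sup_{Y\in\cK}\ell_G(Y)$. Its \emph{integrality gap} is at most $g$ if $\SDP(G)\le g\cdot\OPT(G)$ for all $G$.
\end{definition}

No symmetry or computability is assumed. Linear programs are the case of diagonal matrices. The degree-$t$ sum-of-squares relaxation has size $n^{O(t)}$.

\begin{definition}[Spread]
A distribution $\pi$ on $\cS$ is \emph{spread} if $\Pr_{S\sim\pi}[A\subseteq S]\le(k/n)^{|A|}$ for every $A\subseteq[n]$.
\end{definition}

The uniform distribution on all $k$-sets is spread. So is the uniform distribution on the transversals of $k$ groups of size $n/k$. We prove Theorem~\ref{thm:main} for every family $\cS$ that carries a spread distribution $\pi$, so the proof covers {\sc Max 2CSP}. From now on $S$ and $S'$ are independent draws from $\pi$, and
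\[
v:=|S\cap S'|.
\]

\section{Main Proof}\label{sec:main}

\subsection{Construction}\label{sec:construction}

Fix a relaxation of size $r\ge2$, and set
\[
d:=\left\lceil \e^{41}\left(k^2/n+\ln r\right)\right\rceil,\qquad D:=5d,\qquad a:=\sqrt{k/(24d)} .
\]
The gap is always at least $1$, so Theorem~\ref{thm:main} is trivial for $d>k$ if $c$ is small enough. We assume $d\le k$. In particular, $k$ and $d$ exceed $\e^{40}$.

\paragraph{The graph}
Let $m\le N$. We take $m=N$ for Theorem~\ref{thm:main}, and other values in Section~\ref{sec:random}. Draw $m$ independent samples $(e_t,\xi_t)$ as follows.
\begin{itemize}
\item The pair $e_t$ is uniform among the $N$ pairs of vertices.
\item Independently of $e_t$, the sample is \emph{marked} with probability $2/k$.
\item We set $\xi_t=a$ if the sample is marked, and $\xi_t=-2a/(k-2)$ otherwise.
\end{itemize}
A pair is an edge of $G$ if it is sampled and its first sample is marked. We have $\xi_t\ge-1$, $\E\xi_t=0$ and $\E\xi_t^2=2a^2/(k-2)\le4a^2/k$. Hence
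\begin{equation}\label{eq:sigma}
\sigma:=\frac{m\,\E\xi_t^2}{N}\le\frac1{6d}.
\end{equation}

\paragraph{The signed average}
The product $\prod_t(1+\xi_tx_{e_t}(S))$ is the likelihood ratio of a model in which samples inside $S$ are $1+a$ times more likely to be marked. We keep its terms of degree at most $D$. For $I\subseteq[m]$, define
\[
K_I^{=j}(S):=\sum_{T\subseteq I,\ |T|=j}\ \prod_{t\in T}\xi_t\,x_{e_t}(S),
\qquad K_I^{\le j}:=\sum_{i=0}^{j}K_I^{=i}.
\]
For $t\notin I$ these satisfy
\begin{equation}\label{eq:recursion}
K^{\le D}_{I\cup\{t\}}=K_I^{\le D}+\xi_t\,x_{e_t}K_I^{\le D-1}.
\end{equation}
For a scalar or matrix function $f$ on $\cS$, let
\[
\pE[f]:=\E_S\big[K_{[m]}^{\le D}(S)\,f(S)\big].
\]
This is a random quantity, determined by the samples. We abbreviate $z:=\pE[1]$ and $w:=\pE[e_G]$. Note that $\E z=1$.

\subsubsection*{Useful estimates}

As is usual for low-degree likelihood ratios \cite{KWB19}, second moments depend only on the overlap $v$. Put
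\[
h_j(v):=\frac1{j!}\left(\sigma\binom v2\right)^{j},\qquad H(v):=\sum_{j=0}^Dh_j(v).
\]

\begin{fact}\label{fact:second}
Fix $S,S'$ and $I\subseteq[m]$. The expectation of $K_I^{=i}(S)K_I^{=j}(S')$ over the samples is $0$ if $i\ne j$, and lies in $[0,h_j(v)]$ if $i=j$.
\end{fact}
\begin{proof}
Terms indexed by different sets $T$ are orthogonal, since each $\xi_t$ has mean zero and is independent of everything else. For $i=j$ this leaves $\binom{|I|}j\big(\binom v2\E\xi_1^2/N\big)^j$.
\end{proof}

All truncation errors will be bounded in terms of
\[
\delta:=\E_{S,S'}\Big[8^v\big(h_D(v)+\one_{v>d}\,H(v)\big)\Big].
\]
The following calculation is in the appendix.

\begin{fact}\label{fact:overlap}
\leavevmode
\begin{enumerate}
\item[(a)] $\Pr[v\ge j]\le(k^2/n)^j/j!$ for all $j\ge0$.
\item[(b)] $H(v)\le\e^{11v}$ for all $v$, and $\E H(v)\le\e^{d/12}+1$.
\item[(c)] $\delta\le2\e^{-13d}$.
\end{enumerate}
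\end{fact}

\subsection{The true value and the signed value}

Let $\beta:=8k\ln(\e n/k)$.

\begin{claim}[Soundness]\label{cla:sound}
$\Pr[\OPT(G)>\beta]\le\e^{-7k}$.
\end{claim}
\begin{proof}
Condition on the pairs $e_1,\dots,e_m$. The edges of $G$ are then independent, and each has probability at most $2/k$. So $e_G(S)$ has mean at most $k$. Since $\beta\ge8k$, the Chernoff bound gives $\Pr[e_G(S)\ge\beta]\le(\e k/\beta)^\beta\le\e^{-\beta}$. There are at most $(\e n/k)^k=\e^{\beta/8}$ sets $S$, and $7\beta/8\ge7k$.
\end{proof}

\begin{claim}[Completeness]\label{cla:complete}
If $m=N$, then $\E w\ge ka/2$.
\end{claim}
\begin{proof}
Again condition on the pairs, and fix $S$. Let $t$ be the first occurrence of some pair inside $S$. In the expectation of $\one[t\text{ is marked}]\cdot K_{[m]}^{\le D}(S)$, only the terms $T=\emptyset$ and $T=\{t\}$ survive. Their sum is $\frac2k(1+a)$. Each pair is sampled with probability $1-(1-1/N)^N\ge1-1/\e$. Therefore
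\[
\E w\ge\binom k2\left(1-\frac1\e\right)\frac2k(1+a)\ge\frac{ka}2.\qedhere
\]
\end{proof}

\subsection{From the signed average to a feasible point}

The heart of the paper is the following theorem, proved in Section~\ref{sec:positivity}. The dimension of the matrices plays no role in it.

\begin{theorem}[Positivity]\label{thm:positivity}
Let $(B_S)_{S\in\cS}$ be fixed positive semidefinite matrices of a common dimension, with $\|B_S\|\le1$. Then
\[
\E\,\Phi\big(\pE[B]\big)\le4\e^{-9d}.
\]
\end{theorem}

To apply it we must bound the matrices of the relaxation. We do so by a rescaling in the spirit of \cite{BDP15}.

\begin{lemma}\label{lem:feasible}
There is a random variable $\eta\ge0$ with $\E\eta^2\le\e^{-8d}$ such that, for every outcome of the samples, $z+\eta\ge0$ and
\[
w\le\SDP(G)\cdot(z+\eta)\qquad\text{whenever }\SDP(G)<\infty .
\]
\end{lemma}
\begin{proof}
Let $\hat Y_S=1\oplus Y_S$, a block diagonal matrix of dimension $r+1$. Regard these matrices as operators on the sum $W$ of their ranges. Choose a probability distribution $\lambda$ on $\cS$ that maximizes the determinant on $W$ of $\bar Y:=\sum_S\lambda_S\hat Y_S$. The uniform distribution gives a positive determinant, so $\bar Y$ is positive definite on $W$.

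Differentiating $\ln\det$ at $\bar Y$ in the direction $\hat Y_S-\bar Y$ gives $\tr(\bar Y^{-1}\hat Y_S)\le\dim W\le r+1$. So the positive semidefinite matrices $C_S:=\bar Y^{-1/2}\hat Y_S\bar Y^{-1/2}$ satisfy $\|C_S\|\le r+1$. Let $\eta:=\|(\pE[C])_-\|$. By Theorem~\ref{thm:positivity} and the choice of $d$,
\[
\E\eta^2\le4(r+1)^2\e^{-9d}\le\e^{-8d}.
\]

Since $\pE[C]+\eta I\succeq0$, we have $\pE[\hat Y]+\eta\bar Y\succeq0$. The top left entry of this matrix is $z+\eta$, so $z+\eta\ge0$. For $\eta'>\eta$, consider
\[
Y^*:=\frac{\pE[Y]+\eta'\sum_S\lambda_SY_S}{z+\eta'} .
\]
It is positive semidefinite and is an affine combination of the $Y_S$. Hence $Y^*\in\cK$, and
\[
\SDP(G)\ge\ell_G(Y^*)=\frac{w+\eta'\sum_S\lambda_Se_G(S)}{z+\eta'}\ge\frac{w}{z+\eta'} .
\]
Multiply by $z+\eta'$ and let $\eta'$ decrease to $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $m=N$ and suppose that the gap is at most $g$. By Facts~\ref{fact:second} and~\ref{fact:overlap}(b), $\E z^2\le\E H(v)\le\e^{k}$. Thus $\sqrt{\E(z+\eta)^2}\le2\e^{k/2}$. Claim~\ref{cla:complete} and Lemma~\ref{lem:feasible} give
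\[
\frac{ka}2\le\E w\le g\cdot\E\big[\OPT(G)\,(z+\eta)\big].
\]
Split the last expectation according to whether $\OPT(G)\le\beta$. Since $z+\eta\ge0$, the first part is at most $\beta\,\E(z+\eta)\le2\beta$. By Cauchy--Schwarz and Claim~\ref{cla:sound}, the second part is at most $k^2\cdot2\e^{k/2}\cdot\e^{-7k/2}\le\beta$. Hence
\[
g\ge\frac{ka}{6\beta}=\frac{\sqrt{k/(24d)}}{48\ln(\e n/k)} .
\]
The theorem follows because $d\le2\e^{41}(k^2/n+\ln r)$.
\end{proof}

\section{Positivity}\label{sec:positivity}

This section proves Theorem~\ref{thm:positivity}.

\subsection{Setting up the potential argument}

Consider vectors indexed by the sets $A\subseteq[n]$ with $|A|\le d$. Let $\psi_S$ be the vector with entries $\psi_S(A)=x_A(S)$. For $0\le t\le m$, define the moment matrix
\[
M_t:=\E_S\Big[K_{[t]}^{\le D}(S)\;\psi_S\psi_S^\top\otimes B_S\Big].
\]
Then $M_0\succeq0$, and $\pE[B]$ is the $(\emptyset,\emptyset)$ block of $M_m$. So it suffices to bound $\E\,\Phi(M_m)$.

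Fix $t<m$. Write $M=M_t$, drop the subscript $[t]$ from $K$, and let $(e,\xi)$ be sample number $t+1$. By \eqref{eq:recursion},
\begin{equation}\label{eq:step}
M_{t+1}=M+\xi F_e,\qquad\text{where}\quad F_e:=\E_S\Big[K^{\le D-1}(S)\,x_e(S)\;\psi_S\psi_S^\top\otimes B_S\Big].
\end{equation}

\begin{definition}[Multiplication operators]
For a pair $e$, let $(V_ef)(A):=f(A\cup e)$ if $|A\cup e|\le d$, and $(V_ef)(A):=0$ otherwise. We also write $V_e$ for $V_e\otimes I$.
\end{definition}

An index set contains few of the $N$ pairs, so a random $V_e$ is small on any fixed matrix.

\begin{claim}\label{cla:shift}
$\|V_e\|_{\rm op}\le2$. Moreover, $\E_e\|V_eX\|^2\le\frac{2d^2}{N}\|X\|^2$ for every fixed matrix $X$.
\end{claim}
\begin{proof}
An index set $C\supseteq e$ equals $A\cup e$ for exactly four sets $A$. So $\|V_ef\|^2=4\sum_{C\supseteq e}f(C)^2$, which gives the first bound. Each $C$ contains at most $d^2/2$ pairs. Averaging over $e$ and summing over columns gives the second.
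\end{proof}

\subsection{Truncation errors}

If neither the degree of $K$ nor the size of $A$ were truncated, $F_e$ would equal both $V_eM$ and $V_eMV_e^\top$. Let
\[
Z_e:=F_e-V_eM\qquad\text{and}\qquad Z'_e:=F_e-V_eMV_e^\top .
\]

\begin{lemma}\label{lem:errors}
In expectation over $e$ and the first $t$ samples,
\[
\E\|Z_e\|^2\le\frac{4\delta}N\qquad\text{and}\qquad\E\|Z_e'\|^2\le\frac{25\delta}N .
\]
\end{lemma}
\begin{proof}
Let $\omega_S(A):=x_{A\cup e}(S)\,\one[|A\cup e|>d]$. Then
\[
V_e\psi_S=x_e(S)\psi_S-\omega_S\qquad\text{and}\qquad x_e(S)\,\omega_S=\omega_S .
\]
Define
\begin{align*}
R_1&:=\E_S\big[K^{=D}(S)\,x_e(S)\;\psi_S\psi_S^\top\otimes B_S\big],\\
R_2&:=\E_S\big[K^{\le D}(S)\;\omega_S\psi_S^\top\otimes B_S\big],\\
R_3&:=\E_S\big[K^{\le D-1}(S)\;\psi_S\omega_S^\top\otimes B_S\big].
\end{align*}
Substituting, and using $x_e^2=x_e$, we get $V_eM=F_e+R_1-R_2$ and $F_eV_e^\top=F_e-R_3$. Therefore
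\[
Z_e=R_2-R_1\qquad\text{and}\qquad Z_e'=R_3+Z_eV_e^\top .
\]
By the triangle inequality in $L^2$ and $\|V_e\|_{\rm op}\le2$, it is enough to show $\E\|R_i\|^2\le\delta/N$ for $i=1,2,3$.

Expanding the square,
\[
\|R_1\|^2=\E_{S,S'}\Big[K^{=D}(S)K^{=D}(S')\;x_e(S\cap S')\;\langle\psi_S,\psi_{S'}\rangle^2\,\langle B_S,B_{S'}\rangle\Big].
\]
We have $0\le\langle B_S,B_{S'}\rangle\le1$ and $0\le\langle\psi_S,\psi_{S'}\rangle\le2^v$. The mean of $x_e(S\cap S')$ over $e$ is $\binom v2/N\le2^v/N$. The first $t$ samples are independent of $e$. By Fact~\ref{fact:second}, the mean of $K^{=D}(S)K^{=D}(S')$ over them lies in $[0,h_D(v)]$. Hence $\E\|R_1\|^2\le\E[8^vh_D(v)]/N$.

For $R_2$ and $R_3$, an index $A$ contributes to $\langle\omega_S,\omega_{S'}\rangle$ only if $A\cup e\subseteq S\cap S'$ and $|A\cup e|>d$. So
\[
0\le\langle\omega_S,\omega_{S'}\rangle\le2^v\,x_e(S\cap S')\,\one_{v>d}.
\]
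The same expansion now bounds both $\E\|R_2\|^2$ and $\E\|R_3\|^2$ by $\E[8^v\one_{v>d}H(v)]/N$.
\end{proof}

\subsection{Adding one sample}

The next lemma is deterministic. Its second-order term involves the negative part of $M$ and the two errors, but not the positive part of $M$.

\begin{lemma}[One step]\label{lem:step}
Let $M$ and $F$ be symmetric, let $\|V\|_{\rm op}\le2$, and put $Z=F-VM$ and $Z'=F-VMV^\top$. For every $\xi\ge-1$,
\[
\Phi(M+\xi F)\le\Phi(M)-2\xi\langle M_-,F\rangle+\xi^2\Big(12\|VM_-\|^2+20\|Z\|^2+4\|Z'\|^2\Big).
\]
\end{lemma}
\begin{proof}
Let $P$ be the orthogonal projection onto the range of $M_-$. Put $Q=I-P$ and $M'=M+\xi F$. We compare $M'$ with the positive semidefinite matrix $(QM'Q)_+$. Their difference is $(M'-QM'Q)-(QM'Q)_-$, and these two terms are orthogonal. Hence
\begin{equation}\label{eq:split}
\Phi(M')\le\|M'-QM'Q\|^2+\Phi(QM'Q).
\end{equation}

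\emph{The first term.} Since $QMQ=M_+$, we have $M'-QM'Q=-M_-+\xi(F-QFQ)$. Also $\langle M_-,QFQ\rangle=0$. The decomposition $F-QFQ=FP+PFQ$ is orthogonal, so $\|F-QFQ\|^2\le2\|FP\|^2$. Finally,
\[
FP=VMP+ZP=-VM_-+ZP .
\]
Together these give
\begin{equation}\label{eq:first}
\|M'-QM'Q\|^2\le\Phi(M)-2\xi\langle M_-,F\rangle+\xi^2\big(4\|VM_-\|^2+4\|Z\|^2\big).
\end{equation}

\emph{The second term.} Let $\tau=\sqrt{1+\xi}-1$, so that $2\tau+\tau^2=\xi$. Since $\tau\ge-1$, we have $2+\tau\ge\max(1,|\tau|)$. Thus $|\tau|\le|\xi|$ and $\tau^2\le|\xi|$. With $T=I+\tau V$,
\[
TMT^\top=M+\tau(2F-Z-Z^\top)+\tau^2(F-Z')=M'-\tau(Z+Z^\top)-\tau^2Z' .
\]
Because $QM_-=0$, we have $QTM_-T^\top Q=\tau^2QVM_-V^\top Q$. Therefore
\[
QM'Q=QTM_+T^\top Q+Q\Big(-\tau^2VM_-V^\top+\tau(Z+Z^\top)+\tau^2Z'\Big)Q .
\]
The first summand is positive semidefinite, so $\Phi(QM'Q)$ is at most the squared norm of the second. This gives
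\begin{equation}\label{eq:secondterm}
\begin{aligned}
\Phi(QM'Q)&\le\xi^2\big(2\|VM_-\|+2\|Z\|+\|Z'\|\big)^2\\
&\le\xi^2\big(8\|VM_-\|^2+16\|Z\|^2+4\|Z'\|^2\big).
\end{aligned}
\end{equation}
Substitute \eqref{eq:first} and \eqref{eq:secondterm} into \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positivity}]
Let $\phi_t=\E\,\Phi(M_t)$, so $\phi_0=0$. Apply Lemma~\ref{lem:step} to \eqref{eq:step} with $V=V_e$, and take expectations. The variable $\xi$ has mean zero and is independent of $e$ and of the earlier samples. So the linear term vanishes, and $\E\xi^2$ factors out of the quadratic term.

The pair $e$ is independent of $M_t$, so Claim~\ref{cla:shift} applies with $X=(M_t)_-$. Together with Lemma~\ref{lem:errors}, this yields
\[
\phi_{t+1}\le\phi_t+\frac{\E\xi^2}{N}\big(24d^2\phi_t+180\,\delta\big).
\]
Now $\E\xi^2/N=\sigma/m$ and $180\le48d^2$. Hence
\[
\phi_{t+1}+2\delta\le\left(1+\frac{24\sigma d^2}{m}\right)(\phi_t+2\delta).
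\]
Iterating, and using \eqref{eq:sigma} and Fact~\ref{fact:overlap}(c),
\[
\E\,\Phi\big(\pE[B]\big)\le\phi_m\le2\delta\,\e^{24\sigma d^2}\le4\e^{-13d}\,\e^{4d}=4\e^{-9d}.\qedhere
\]
\end{proof}

\section{Random graphs}\label{sec:random}

For $k=\lfloor\sqrt n\rfloor$ the variables $z$ and $w$ are concentrated. Lemma~\ref{lem:feasible} can then be used for almost every graph.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $\pi$ be uniform on all $k$-sets. Here $d=\Theta(\ln r)$, so $d\to\infty$ and $d\le k$ for large $n$.

Draw $m$ from the Poisson distribution with mean $N\ln2$. The pairs are then sampled independently, each with probability $1/2$. So $G$ has exactly the distribution $G(n,1/k)$. With probability $1-o(1)$ we have $N/2\le m\le N$ and $|E(G)|=(1+o(1))N/k$. The bound on $\OPT(G)$ follows from Claim~\ref{cla:sound}. The expectations below are conditional on a value $m\in[N/2,N]$, and the bounds are uniform in that value.

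Since $h_j\le h_1h_{j-1}$, Fact~\ref{fact:overlap}(b) gives
\begin{equation}\label{eq:Hminus}
H(v)-1\le\sigma v^2\e^{11v}.
\end{equation}
By Fact~\ref{fact:overlap}(a), $\Pr[v\ge j]\le1/j!$. Hence Fact~\ref{fact:second} gives
\[
\E(z-1)^2\le\E[H(v)-1]=O(1/d).
\]

We turn to $w$. Let $\theta=\binom k2/N$, the probability that $S$ contains a given pair. For $t\in[m]$ and $I=[m]\setminus\{t\}$, put
\[
\zeta_t:=\E_S\big[K_I^{\le D}(S)\ \big|\ e_t\subseteq S\big],\qquad
\zeta'_t:=\E_S\big[K_I^{\le D-1}(S)\ \big|\ e_t\subseteq S\big].
\]
Both are independent of $\xi_t$, and \eqref{eq:recursion} gives $\pE[x_{e_t}]=\theta(\zeta_t+\xi_t\zeta_t')$.

Conditioned on $e_t\subseteq S\cap S'$, the number $v-2$ is the overlap of two independent uniform $(k-2)$-subsets of a set of size $n-2$. Since $(k-2)^2\le n-2$, the proof of Fact~\ref{fact:overlap}(a) shows that $v-2\ge j$ with conditional probability at most $1/j!$. By Fact~\ref{fact:second} and \eqref{eq:Hminus}, both $\E(\zeta_t-1)^2$ and $\E(\zeta'_t-1)^2$ are $O(1/d)$.

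The quantity $w$ is the sum of $\pE[x_{e_t}]$ over the marked first occurrences $t$, and there are $|E(G)|$ of these. Bounding the deviation by a sum over all marked samples,
\begin{align*}
\E\Big|\,w-\theta(1+a)|E(G)|\,\Big|
&\le\sum_{t=1}^m\frac{2\theta}k\,\E\big[\,|\zeta_t-1|+a|\zeta_t'-1|\,\big]\\
&=O\big(k(1+a)/\sqrt d\,\big).
\end{align*}
With probability $1-o(1)$ we have $\theta|E(G)|=(1+o(1))k/2$. So, by Markov's inequality, with probability $1-o(1)$ both $w\ge k(1+a)/3$ and $z+\eta\le4/3$. Lemma~\ref{lem:feasible} then gives
\[
\SDP(G)\ge ka/4=\Omega\big(k\,n^{1/4}/\sqrt{\log r}\big).\qedhere
\]
\end{proof}

\appendix

\section{Useful estimates}

\begin{proof}[Proof of Fact~\ref{fact:overlap}]
(a) Fix $S$ and take a union bound over its subsets of size $j$. Since $\pi$ is spread,
\[
\Pr[v\ge j]\le\binom kj(k/n)^j\le(k^2/n)^j/j! .
\]
We have $j!\ge(j/\e)^j$ and $d\ge\e^{41}k^2/n$. So, for use in the other two parts,
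\begin{equation}\label{eq:tail}
\Pr[v\ge j]\le\e^{-40j}\qquad\text{for all }j\ge d.
\end{equation}

(b) By \eqref{eq:sigma},
\[
h_j(v)\le\frac1{j!}\left(\frac{v^2}{12d}\right)^j=\left(\frac vd\right)^{2j}\frac{(d/12)^j}{j!} .
\]
For $v\le d$ this gives $H(v)\le\e^{v^2/(12d)}\le\e^{v/12}$. For $v>d$, since $D=5d$, it gives
\[
H(v)\le(v/d)^{10d}\,\e^{d/12}\le\e^{10v+v/12}\le\e^{11v}.
\]
By \eqref{eq:tail}, $\E H(v)\le\e^{d/12}+\sum_{j>d}\e^{-29j}\le\e^{d/12}+1$.

(c) For $v\le d$,
\[
8^vh_D(v)\le8^d\left(\frac{\e d}{12D}\right)^{D}=\Big(8\,(\e/60)^5\Big)^d\le\e^{-13d}.
\]
For $v>d$, use $h_D\le H$, part (b) and \eqref{eq:tail}. These values of $v$ contribute at most
\[
\sum_{j>d}\e^{-40j}\cdot2\cdot8^j\e^{11j}\le2\sum_{j>d}\e^{-26j}\le\e^{-13d}
\]
to $\delta$. Adding the two contributions gives $\delta\le2\e^{-13d}$.
\end{proof}

\section{Parameters in the proof}

The parameters are fixed in the following order.
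\begin{itemize}
\item $d=\lceil\e^{41}(k^2/n+\ln r)\rceil$ bounds the size of the index sets. The term $k^2/n$ makes overlaps above $d$ rare, and the term $\ln r$ pays for the rescaling in Lemma~\ref{lem:feasible}.
\item $D=5d$ is the degree at which the likelihood ratio is truncated.
\item $a=\sqrt{k/(24d)}$ is the planted signal. It gives $\sigma\le1/(6d)$, so the growth factor $\e^{24\sigma d^2}\le\e^{4d}$ is outweighed by the truncation error $\delta\le2\e^{-13d}$.
\item $\beta=8k\ln(\e n/k)$ bounds the true optimum, and the resulting gap is $ka/(6\beta)$.
\end{itemize}

\end{document}
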